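\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The Muskat problem as a limit of thin layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in the stable regime and in every dimension, a solution of the Muskat equation with enough Sobolev regularity is a limit of smooth solutions of the incompressible porous media equation on its whole interval of existence. A monotone transition layer of width $\eps$ stays within distance $C\eps$ of the Muskat interface. No analyticity or smallness is assumed.
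\end{abstract}

\maketitle

\section{Introduction}
The incompressible porous media (IPM) equation governs a fluid of variable density that moves through a porous medium under gravity. When the density takes only two values, it reduces to the Muskat equation for the interface. The two models behave very differently: the first is a transport equation without smoothing, and the second is parabolic. An interface between miscible fluids has a small positive thickness, so one would like to know that the Muskat equation describes thin layers.

We write points as $(x,y)\in\R^d\times\R$, $d\ge1$, and denote the upward unit vector by $e_y$. With all physical constants equal to one, the IPM equation is
\begin{equation}\label{IPM}
\partial_t\rho+\dv_{x,y}(\rho u)=0,\qquad \dv_{x,y}u=0,\qquad u+\nabla_{x,y}p=-\rho e_y,
\end{equation}
with $u(t)\in L^2(\R^{d+1})$. The symbols $\nabla$ and $\dv$ without a subscript act on $x$ only. If $\rho=\mathbf 1_{\{y<f(x)\}}$, then $\Delta_{x,y}p$ is the image of the Lebesgue measure under $x\mapsto(x,f(x))$. The computation of C\'ordoba and Gancedo \cite{CG07} then shows that, on the interface, $u\cdot(-\nabla f,1)$ equals
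\begin{equation}\label{defM}
\cM(f)(x)=\frac1{|\mathbb S^d|}\,\mathrm{P.V.}\int_{\R^d}\frac{\alpha\cdot\nabla f(x)-\delta_\alpha f(x)}{\big(|\alpha|^2+(\delta_\alpha f(x))^2\big)^{\frac{d+1}2}}\,d\alpha,
\end{equation}
where $\delta_\alpha f(x)=f(x)-f(x-\alpha)$. The Muskat equation in the stable regime, with the heavier fluid below, is
\begin{equation}\label{Muskat}
\partial_tf=\cM(f).
\end{equation}

Each of the two equations has been studied at length. Equation \eqref{Muskat} is locally well posed in subcritical Sobolev spaces \cite{CG07,NP,MP}. At critical regularity we mention the work of Cameron \cite{Cam}, of Alazard and Nguyen \cite{AN}, and of Chen, Nguyen and Xu \cite{CNX}, who solved it for arbitrary data in $\dot C^1\cap L^2$. Large graphs can turn over in finite time \cite{CCFGL}. For \eqref{IPM}, local existence of smooth solutions is proved in \cite{CGO}, stability of linear stratification in \cite{El}, and growth of derivatives in \cite{KY}. For a layer of width $\eps$ the classical theory only gives a lifespan of order $\eps$. This is because a tilted layer carries a shear of size $1/\eps$. Weak compactness does not identify the limit either. Weak solutions of \eqref{IPM} that start from a sharp interface are not unique \cite{Sz,CCF}, and F\"orster and Sz\'ekelyhidi \cite{FS} showed that this happens even for non-horizontal interfaces in the stable regime. Finitely many interfaces at fixed distances from each other are treated in \cite{CG10,BM,Wang}. The closest work to ours is that of Castro and Zou \cite{CZ}. They consider two interfaces in the plane at distance of order $\eps$, and they obtain a lifespan independent of $\eps$ for analytic data.

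To our knowledge, it has not been shown that smooth solutions of \eqref{IPM} with a thin layer survive for a time of order one and converge to the solution of \eqref{Muskat}. We also know of no uniform lifespan for nearby interfaces outside the analytic class. The following theorem gives both.

\begin{theorem}\label{main}
Let $T>0$ and $A\ge2$, and let $f\in C([0,T];H^{d+8}(\R^d))$ solve \eqref{Muskat}. There exist $\eps_0,C>0$, depending only on $d$, $T$, $A$ and $\sup_t\|f(t)\|_{H^{d+8}}$, such that the following holds for $0<\eps\le\eps_0$.

Let $\vartheta:\R\to[0,1]$ be non-increasing, equal to $1$ on $(-\infty,-1)$ and to $0$ on $(1,\infty)$. Let $\gamma:\R^d\times[-1,1]\to\R$ satisfy
\[
\sup_{s}\big(\|\gamma(\cdot,s)\|_{H^{d+6}}+\|\partial_s\gamma(\cdot,s)\|_{H^{d+6}}\big)\le A,\qquad 1+\partial_s\gamma\ge A^{-1}.
\]
Let $\rho_0$ be equal to $\vartheta(s)$ on the graph $y=f(0,x)+\eps(s+\gamma(x,s))$ for $|s|\le1$, to $1$ below these graphs, and to $0$ above them. Then \eqref{IPM} has a weak solution $\rho$ on $[0,T]$ with datum $\rho_0$. It equals $\vartheta(s)$ on a graph $y=f_s(t,x)$ for $|s|\le1$, it equals $1$ below these graphs and $0$ above them, and
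\begin{equation}\label{mainest}
\|f_s(t)-f(t)\|_{L^\infty}\le C\eps,\qquad \frac{\eps}{C}\le\partial_sf_s\le C\eps,\qquad \|f_s(t)-\eps s\|_{H^{d+4}}\le C.
\end{equation}
If $\vartheta$ is smooth and $\rho_0-\vartheta(y/\eps)\in H^\infty(\R^{d+1})$, then $\rho$ is the unique classical solution with $\rho-\vartheta(y/\eps)\in C([0,T];H^\infty)$.
\end{theorem}

\begin{remark}
The basic example is $\rho_0=\vartheta\big((y-f(0,x))/\eps\big)$. The theorem says that $\rho=\mathbf 1_{\{y<f\}}$ outside the strip $|y-f(t,x)|\le C\eps$. The rate is optimal, because the layer keeps a width of order $\eps$. A piecewise constant $\vartheta$ gives the multi-phase Muskat problem. For that problem we obtain, in Sobolev spaces, a lifespan independent of the number of interfaces and of the distances between them.
\end{remark}

\begin{remark}
A sign condition on $\vartheta'$ is needed, since an upward jump of the density makes the problem ill posed in Sobolev spaces \cite{CG07}. We have not optimized the Sobolev exponents. Molecular diffusion and viscosity contrast are not considered.
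\end{remark}

The approximation extends to solutions that are regular only for positive times. This is the behavior of the $C^1$ solutions of \cite{CNX}.

\begin{corollary}\label{cor}
Let $f\in C([0,T];L^\infty)\cap C((0,T];H^{d+8})$ solve \eqref{Muskat} for $t>0$, and let $T'<T$. Then there are classical solutions $\rho^j$ of \eqref{IPM} on $[0,T']$ and numbers $\eps_j\to0$ such that $\rho^j=\mathbf 1_{\{y<f\}}$ wherever $|y-f(t,x)|>\eps_j$.
\end{corollary}

The plan of the proof resembles that of Chen, Nguyen and Xu \cite{CNX}. They write the solution as a regular reference solution plus a remainder that is rough but has small slope. They then run a continuity argument between two bounds. One is a high-order energy inequality, valid while the Lipschitz norm is controlled. The other is a Lipschitz estimate of the remainder, in which the high norm enters only weakly. They compare two solutions by evaluating the equation at a maximum point of the difference. We take this last step from them to obtain the rate in \eqref{mainest}. Our reference is the Muskat solution. Our remainder has small horizontal slope, but its vertical derivative is of size one and may be discontinuous.

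Our energy inequality differs from theirs, because the equation for a layer is not parabolic. We measure a derivative of the level sets by the $L^2$ norm of an incompressible displacement that produces it. This choice is suggested by the gradient flow structure found by Otto \cite{Otto} and by the role of convex pressures in the work of Brenier \cite{Br}. The use of tangential regularity alone goes back to Chemin \cite{Ch}. Coordinates that follow the density levels are classical for stratified fluids; see for example \cite{BD}.

In the rest of this section we pass to such coordinates, and we state a well-posedness theorem that is uniform in the density profile. Section \ref{sec2} contains the estimates for the velocity and for the linearized system. In Section \ref{sec3} we propagate the tangential regularity and construct local solutions. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec4}, and the stability estimate in Section \ref{sec5}. Two auxiliary proofs are left to the appendix.

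\subsection{Reformulation}
Fix a bounded profile $\Theta=\Theta(z)$. We look for a density of the form
\[
\rho(t,x,\varphi(t,x,z))=\Theta(z),\qquad \varphi=z+\phi,\qquad h:=\partial_z\varphi>0.
\]
Write $u(t,x,\varphi)=(v,q)\in\R^d\times\R$ and $D=(\nabla,\partial_z)$, and set
\[
b=q+\Theta,\qquad w=q-v\cdot\nabla\phi,\qquad V=v+b\nabla\phi,\qquad W=(hv,w).
\]
With $\Pi=p(t,x,\varphi)+\int_0^z\Theta$, incompressibility and Darcy's law become
\begin{equation}\label{darcy}
\dv(hv)+\partial_zw=0,\qquad (v,0)+qD\varphi+\Theta D\phi+D\Pi=0.
\end{equation}
Here $(v,0)+qD\varphi=BW$, where
\[
B=h^{-1}\big(\operatorname{diag}(1,\dots,1,0)+D\varphi\otimes D\varphi\big),\qquad BW\cdot W=h(|v|^2+q^2).
\]
Suppose that $D\phi\in L^2\cap L^\infty$ and $1/h\in L^\infty$. Then $B$ is bounded and uniformly positive. The Lax--Milgram lemma, on the space of divergence-free $L^2$ fields, gives a unique solution $W\in L^2$ of \eqref{darcy}. It depends linearly on $\Theta$.

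We let $\phi$ evolve by
\begin{equation}\label{evol}
\partial_t\phi=w+g,
\end{equation}
where $g$ is a given function. With $D_t=\partial_t+v\cdot\nabla$, this implies
\begin{equation}\label{evol2}
D_t\phi=q+g,\qquad \partial_th+\dv(hv)=\partial_zg.
\end{equation}
Let $Z(t,x,\cdot)$ be the inverse of $\varphi(t,x,\cdot)$. For the solutions considered below, $Z$ is Lipschitz and
\begin{equation}\label{Zeq}
\partial_tZ+u\cdot\nabla_{x,y}Z=-g(t,x,Z)\,\partial_yZ.
\end{equation}
By mollifying $\Theta$ we see that $\rho=\Theta(Z)$ is a weak solution of \eqref{IPM} whenever $g$ vanishes for $z$ in a fixed neighborhood of $\operatorname{supp}\Theta'$. The main case is $g=0$. A nonzero $g$ will be used to keep the coordinates from folding away from the layer.

\subsection{Notations and local theory}
Throughout the paper $n=d+2$ and $k=n+3=d+5$. We put $\cH^m=L^2_z(H^m_x)$ and $\cL^m=L^\infty_z(H^m_x)$. We denote by $\cX^m$ the space with norm
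\[
\|F\|_m=\|F\|_{\cH^m}+\|\partial_zF\|_{\cH^{m-1}}.
\]
The role of the Lipschitz norm is played by
\[
\cK(\phi)=\|\phi\|_{n+1}+\|\nabla\phi\|_{\cL^n}+\|h-1\|_{\cL^n}+\|1/h\|_{L^\infty}.
\]
We say that $(\Theta,g)$ is \emph{$M$-admissible} if $\Theta\in BV(\R)$ and
\[
|\Theta|\le M,\qquad \Theta'\le M\ \text{ as a measure},\qquad \sup_t\big(\|g\|_k+\|\partial_zg\|_{\cL^n}\big)\le M.
\]
No lower bound is imposed on $\Theta'$. A \emph{solution} on $[0,T]$ is a function $\phi\in L^\infty(0,T;\cX^k)\cap\mathrm{Lip}([0,T];\cX^1)$ that satisfies $h>0$, $\sup_t\cK(\phi(t))<\infty$ and \eqref{evol}.

\begin{theorem}\label{local}
For all $M,K_0,E_0$ there exists $\tau=\tau(d,M,K_0,E_0)>0$ with the following property. If $(\Theta,g)$ is $M$-admissible, $\partial_z\phi_0>-1$, $\cK(\phi_0)\le K_0$ and $\|\phi_0\|_k\le E_0$, then \eqref{evol} has a unique solution on $[0,\tau]$ with datum $\phi_0$. It satisfies $\cK(\phi(t))\le2K_0$. If moreover $m\ge k$, $\phi_0\in\cX^m$ and $g\in L^\infty_t\cX^m$, then $\phi\in L^\infty(0,\tau;\cX^m)$.
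\end{theorem}

Thus sharp interfaces, smooth layers and every monotone profile between them are covered by one statement. Uniqueness in this class, and continuity with respect to the profile, come from the next proposition.

\begin{proposition}\label{stab}
Let $\phi$ and $\bar\phi$ be solutions on $[0,T]$ associated with $M$-admissible pairs $(\Theta,g)$ and $(\bar\Theta,\bar g)$. Assume that $\cK(\phi),\cK(\bar\phi)\le K$. Then, with $C=C(d,M,K,T)$,
\begin{multline*}
\sup_{t\le T}\big(\|\phi-\bar\phi\|_1+\|(v-\bar v,q-\bar q,W-\bar W)\|_{L^2}\big)\\
\le C\Big(\|(\phi-\bar\phi)(0)\|_1+\|\Theta-\bar\Theta\|_{L^2(\R)}+\int_0^T\|g-\bar g\|_1\,dt\Big).
\end{multline*}
\end{proposition}

Solutions will be built by regularizing the data. The following fact is proved in the appendix.

\begin{lemma}\label{smooth}
Let $\Theta\in C_b^\infty(\R)$, $g\in C([0,\infty);H^\infty(\R^{d+1}))$ and $\phi_0\in H^\infty(\R^{d+1})$, with $\inf\partial_z\phi_0>-1$. Then \eqref{evol} has a local solution in $C^1_tH^\infty(\R^{d+1})$. It can be continued as long as $\cK(\phi)$ stays bounded.
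\end{lemma}

We recall the inequalities that we use. On $\R^d$ we have $H^{n-1}\subset W^{1,\infty}$ and $H^n\subset W^{2,\infty}$. Integration in $z$ gives
\begin{equation}\label{trace}
\|F\|_{\cL^j}^2\le2\|F\|_{\cH^j}\|\partial_zF\|_{\cH^j},\qquad\text{hence}\qquad \|F\|_{\cL^{m-1}}\le\|F\|_m.
\end{equation}
The symbol $\partial^a$ always denotes a derivative in $x$. For multi-indices $0<c<a$ with $|a|\le m$, the Gagliardo--Nirenberg inequality gives
\begin{equation}\label{GN}
\|\partial^cF\,\partial^{a-c}G\|_{L^2_x}\le C\big(\|\nabla F\|_{L^\infty}\|G\|_{H^{m-1}}+\|\nabla G\|_{L^\infty}\|F\|_{H^{m-1}}\big).
\end{equation}
We also use the standard Moser estimates for products, compositions and commutators; see \cite[Chapter 2]{BCD}. All constants may depend on $d$.

\section{A priori estimates}\label{sec2}

\subsection{Estimate of the velocity}
The tangential velocity jumps wherever $\Theta$ does, but the combinations $V$ and $w$ do not. Indeed, the second equation in \eqref{darcy} reads $V=-\nabla\Pi$ and $qh+\Theta\partial_z\phi=-\partial_z\Pi$. Therefore
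\begin{equation}\label{dz}
\partial_zw=-\dv(hv),\qquad \partial_zV=\nabla(qh+\Theta\partial_z\phi).
\end{equation}
The velocity is recovered from $V$ and $w$ by the algebraic formulas
\begin{equation}\label{alg}
b=\frac{\Theta+w+V\cdot\nabla\phi}{1+|\nabla\phi|^2},\qquad q=b-\Theta,\qquad v=V-b\nabla\phi.
\end{equation}

\begin{lemma}\label{vel}
Let $|\Theta|\le M$, $h>0$ and $\cK(\phi)\le K$. For every integer $m\ge n$,
\begin{equation}\label{velest}
\|(v,q)\|_{\cH^m}+\|(V,w)\|_m+\|(v,q)\|_{\cL^{m-1}}\le C(m,M,K)\|\phi\|_{m+1}.
\end{equation}
In particular $v$, $q$, $\nabla v$, $\nabla q$, $\partial_zV$ and $\partial_zw$ are bounded by $C(M,K)$.
\end{lemma}

The proof is given in the appendix. By this lemma, $w$, $V$ and $\nabla\phi$ are bounded and Lipschitz in $z$. If $\Theta'\le M$, then \eqref{alg} yields, in the sense of distributions,
\begin{equation}\label{sign}
\partial_zb\le\frac{\Theta'}{1+|\nabla\phi|^2}+C(M,K)\le C(M,K).
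\end{equation}
Since $b=-\partial_yp$, this says that the pressure is semiconvex in $y$. It is the only place where the one-sided bound on $\Theta'$ is used.

\subsection{Estimate of the linearized system}
The next proposition is the key estimate of the paper. It will be applied both to derivatives of one solution and to differences of two solutions.

\begin{proposition}\label{lin}
Let $\phi$ be a solution on $[0,T]$ for an $M$-admissible pair, with $\cK(\phi)\le K$. Suppose that $\eta\in L^\infty_t\cX^1$ and $v',q',D\Pi',r_1,r_2,r_3\in L^\infty_tL^2$ satisfy
\begin{align}
D_t\eta+v'\cdot\nabla\phi-q'&=r_1,\label{La}\\
\partial_t\partial_z\eta+\dv\big(v\,\partial_z\eta+hv'+r_2\big)&=0,\label{Lb}\\
(v',0)+q'D\varphi+bD\eta+D\Pi'&=r_3.\label{Lc}
\end{align}
Suppose also that $\partial_z\eta(0)=-\dv Y_0$ for some $Y_0\in L^2$. Then, with $r=(r_1,r_2,r_3)$ and $C=C(M,K,T)$,
\[
\|\eta(t)\|_{L^2}+\|\partial_z\eta(t)\|_{\cH^{-1}}\le C\Big(\|\eta(0)\|_{L^2}+\|Y_0\|_{L^2}+\int_0^t\|r\|_{L^2}\,dt'\Big).
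\]
\end{proposition}

\begin{proof}
We first construct the displacement. By Lemma \ref{vel}, $v\in L^\infty_t\cL^{n+1}$. For almost every $z$, let $Y$ solve the linear transport equation
\[
D_tY+(\dv v)Y-Y\cdot\nabla v=hv'+r_2,\qquad Y(0)=Y_0.
\]
Then $Y\in C_tL^2$. We have the identity
\[
\dv\big(v\cdot\nabla Y+(\dv v)Y-Y\cdot\nabla v\big)=\dv(v\dv Y).
\]
Together with \eqref{Lb}, it shows that $e=\partial_z\eta+\dv Y$ solves $\partial_te+\dv(ev)=0$ with $e(0)=0$. Hence
\begin{equation}\label{divfree}
\dv Y+\partial_z\eta=0.
\end{equation}

Set
\[
\zeta=Y/h,\qquad \xi=\eta+\zeta\cdot\nabla\phi,\qquad E=\iint h\big(|\zeta|^2+\xi^2\big)\,dx\,dz.
\]
The quantity $E$ is comparable to $\|Y\|_{L^2}^2+\|\eta\|_{L^2}^2$. By \eqref{evol2} and \eqref{La},
\begin{align*}
D_t\zeta&=v'+R,\qquad\text{where } R=\zeta\cdot\nabla v+h^{-1}(r_2-\zeta\,\partial_zg),\\
D_t\xi&=q'+r_1+R\cdot\nabla\phi+\zeta\cdot D_t\nabla\phi.
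\end{align*}
The function $D_t\nabla\phi=\nabla(q+g)-\sum_i\partial_i\phi\,\nabla v_i$ is bounded, and so is $\partial_zg$. Using the equation for $h$, we obtain
\begin{equation}\label{E1}
\frac12\frac{dE}{dt}\le\iint h(\zeta\cdot v'+\xi q')+C\big(E+\|r\|_{L^2}E^{1/2}\big).
\end{equation}

It remains to bound the integral, which contains the top-order terms. Its integrand is
\[
h(\zeta\cdot v'+\xi q')=\big((v',0)+q'D\varphi\big)\cdot(Y,\eta).
\]
We substitute \eqref{Lc}. By \eqref{divfree}, the field $(Y,\eta)$ is orthogonal to $D\Pi'$ in $L^2$. Thus
\[
\iint h(\zeta\cdot v'+\xi q')=-\iint b\big(Y\cdot\nabla\eta+\eta\,\partial_z\eta\big)+\iint r_3\cdot(Y,\eta).
\]
We integrate by parts in $x$ and use \eqref{divfree} again:
\[
-\iint b\big(Y\cdot\nabla\eta+\eta\,\partial_z\eta\big)=\iint\eta\,Y\cdot\nabla b-\iint b\,\partial_z(\eta^2).
\]
The first term is at most $CE$, because $\nabla b=\nabla q$ is bounded. For the second, note that $\eta^2$ is non-negative and belongs to $W^{1,1}(\R^{d+1})$, while $b$ is bounded. So \eqref{sign} gives, by density,
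\[
-\iint b\,\partial_z(\eta^2)\le C\iint\eta^2.
\]
Inserting these bounds in \eqref{E1}, we find $E'\le C(E+\|r\|_{L^2}E^{1/2})$. Gronwall's lemma and the inequality $\|\partial_z\eta\|_{\cH^{-1}}\le\|Y\|_{L^2}$ finish the proof.
\end{proof}

\section{Propagate the tangential regularity}\label{sec3}

\begin{proposition}\label{high}
Let $m\ge k$, and let $\phi\in L^\infty_t\cX^{m+1}$ be a solution on $[0,T]$ for an $M$-admissible pair with $g\in L^\infty_t\cX^m$. If $\cK(\phi)\le K$, then
\[
\sup_{t\le T}\|\phi(t)\|_m\le C(m,M,K,T)\Big(\|\phi(0)\|_m+\int_0^T\|g\|_m\,dt\Big).
\]
\end{proposition}

\begin{proof}
Let $1\le|a|\le m$, and choose $j$ with $a_j\ge1$. We apply $\partial^a$ to \eqref{evol2} and to the second equation in \eqref{darcy}. This gives \eqref{La}--\eqref{Lc} for $(\eta,v',q',\Pi')=\partial^a(\phi,v,q,\Pi)$, with
\begin{align*}
r_1&=\partial^ag-\sum_{0<c<a}\binom ac\partial^cv\cdot\nabla\partial^{a-c}\phi,\\
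r_2&=-e_j\,\partial^{a-e_j}\partial_zg+\sum_{0<c<a}\binom ac\partial^ch\,\partial^{a-c}v,\\
r_3&=-\sum_{0<c<a}\binom ac\partial^cq\,D\partial^{a-c}\phi.
\end{align*}
We can take $Y_0=-e_j\partial^{a-e_j}\partial_z\phi(0)$. The functions $\nabla v$, $\nabla q$ and $\nabla D\phi$ are bounded by $C(M,K)$. Therefore \eqref{GN} and Lemma \ref{vel} give
\[
\|r\|_{L^2}\le C\big(\|(v,q)\|_{\cH^{m-1}}+\|D\phi\|_{\cH^{m-1}}+\|g\|_m\big)\le C\big(\|\phi\|_m+\|g\|_m\big).
\]
By Proposition \ref{lin},
\[
\|\partial^a\phi(t)\|_{L^2}+\|\partial^a\partial_z\phi(t)\|_{\cH^{-1}}\le C\Big(\|\phi(0)\|_m+\int_0^t\big(\|\phi\|_m+\|g\|_m\big)\Big).
\]
The same inequality holds for $a=0$. Indeed, \eqref{evol} and \eqref{evol2} imply
\[
\|\partial_t\phi\|_{L^2}+\|\partial_th\|_{\cH^{-1}}\le C\big(\|W\|_{L^2}+\|g\|_1\big).
\]
The sum of the left-hand sides over $|a|\le m$ is equivalent to $\|\phi(t)\|_m$. We conclude by Gronwall's lemma.
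\end{proof}

The norm of $h$ in $\cL^n$ is not controlled by $\|\phi\|_k$, so we estimate it level by level. For almost every $z$, the usual $H^n$ estimate for the transport equation in \eqref{evol2} reads
\begin{equation}\label{hest}
\frac d{dt}\|h-1\|_{H^n}\le C\|v\|_{H^{n+1}}\big(1+\|h-1\|_{H^n}\big)+\|\partial_zg\|_{H^n}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{local}]
Assume first that the data are as in Lemma \ref{smooth}. Consider a time interval contained in $[0,1]$, starting at $0$, on which $\cK(\phi)\le2K_0$. In this paragraph constants depend only on $M,K_0,E_0$. Proposition \ref{high} gives $\|\phi\|_k\le C$. Lemma \ref{vel} with $m=k-1=n+2$ then gives
\[
\|\partial_t\phi\|_{n+2}+\|v\|_{\cL^{n+1}}+\|\partial_th\|_{L^\infty}\le C.
\]
By \eqref{trace}, this also bounds $\partial_t\nabla\phi$ in $\cL^n$. Combining these estimates with \eqref{hest}, we obtain $\cK(\phi(t))\le K_0+C_1t$. Put $\tau=\min\{1,K_0/(2C_1)\}$. By continuity and Lemma \ref{smooth}, the solution exists on $[0,\tau]$ and satisfies $\cK(\phi)\le2K_0$ there.

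For general data, we mollify $\Theta$ in $z$, $\phi_0$ in $(x,z)$, and $g$ in $(t,x,z)$. This preserves all the hypotheses with the same constants. The mollified data converge to the given ones in the norms on the right-hand side of Proposition \ref{stab}; for $\Theta$ this uses $\Theta\in BV$. By that proposition, the corresponding smooth solutions $\phi^j$ converge in $C([0,\tau];\cX^1)$ and the fields $W^j$ converge in $C([0,\tau];L^2)$. The limit satisfies \eqref{darcy} and \eqref{evol}. The bound on $\cK$ and the bounds of Proposition \ref{high} pass to the limit, at every time, by weak lower semicontinuity. Uniqueness follows from Proposition \ref{stab}.
\end{proof}

\section{Complete the proof of Theorem \ref{main}}\label{sec4}
In this section $C_0$ and $c_0$ denote positive constants that depend only on $d$, $T$, $A$ and $\sup_t\|f\|_{H^{k+3}}$. Note that $k+3=d+8$.

\subsection{The reference solution}
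Choose $\chi_0\in C_c^\infty(\R)$ with $\chi_0=1$ on $[-1,1]$ and $\|\chi_0'\|_{L^\infty}\|f\|_{L^\infty_{t,x}}\le\frac12$. Set
\[
\bar\Theta=\mathbf 1_{\{z<0\}},\qquad \bar\phi(t,x,z)=\chi_0(z)f(t,x).
\]
Then $\bar h\ge\frac12$ and $\cK(\bar\phi)+\|\bar\phi\|_{k+3}\le C_0$. Let $\bar v,\bar q,\bar w,\bar V$ be given by \eqref{darcy}. Equation \eqref{Muskat} says that $\partial_tf=\bar w|_{z=0}$. Hence $\bar\phi$ solves \eqref{evol} with
\[
\bar g=\chi_0\,\bar w|_{z=0}-\bar w,\qquad \partial_z\bar g=\chi_0'\,\bar w|_{z=0}+\dv(\bar h\bar v).
\]
Lemma \ref{vel} with $m=k+2$ gives $\|\bar w\|_{k+2}+\|\bar v\|_{\cL^{k+1}}\le C_0$. Since $\bar g$ vanishes at $z=0$, it follows that
\begin{equation}\label{gbar}
\|\bar g\|_{k+1}+\|\partial_z\bar g\|_{\cL^k}\le C_0,\qquad \|\bar g(t,\cdot,z)\|_{H^k}\le C_0|z|.
\end{equation}

We now define the data of the layer. Let $\chi(z)=1$ for $|z|\le2\eps$ and $\chi(z)=0$ for $|z|\ge\sqrt{2\eps}$, and let $\chi$ be affine in $\log|z|$ in between. Then $|z\chi'(z)|\le2/|\log2\eps|$. With $s(z)=\max\{-1,\min\{1,z/\eps\}\}$, put
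\[
\Theta(z)=\vartheta(z/\eps),\qquad g=(1-\chi)\bar g,\qquad \phi_0=\chi_0(z)\big(f(0,x)+\eps\gamma(x,s(z))\big).
\]
These data describe the density $\rho_0$, and $g$ vanishes near $\operatorname{supp}\Theta'$. So a solution of \eqref{evol} yields a solution of \eqref{IPM} with datum $\rho_0$.

By \eqref{gbar}, both $(\Theta,g)$ and $(\bar\Theta,\bar g)$ are $C_0$-admissible, and $\|g\|_{k+1}\le C_0$. The function $h_0=1+\partial_z\phi_0$ satisfies
\begin{equation}\label{h0}
h_0\ge A^{-1}\ \text{ for }|z|<\eps,\qquad |h_0-\bar h(0)|\le C_0\eps\ \text{ for }|z|>\eps.
\end{equation}
For small $\eps$ we thus have $\cK(\phi_0)+\|\phi_0\|_{k+1}\le C_0$. Finally,
\begin{equation}\label{close}
\|\phi_0-\bar\phi(0)\|_1+\|\Theta-\bar\Theta\|_{L^2}+\sup_t\|g-\bar g\|_1\le C_0\eps^{1/4},
\end{equation}
because $g-\bar g=-\chi\bar g$ is supported in $|z|\le\sqrt{2\eps}$.

\subsection{Estimate of the remainder}
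\begin{proposition}\label{boot}
There exist $K_*,E_*,\eps_0>0$, with the same dependence as $C_0$, such that the following holds for $\eps\le\eps_0$. Let $t_1\le T$, and let $\phi\in L^\infty(0,t_1;\cX^{k+1})$ be a solution with the above data. If $\cK(\phi)\le2K_*$ on $[0,t_1]$, then $\cK(\phi)\le K_*$ and $\|\phi\|_k\le E_*$ on $[0,t_1]$.
\end{proposition}

\begin{proof}
The number $K_*$ will be fixed at the end. We write $C_*$ for constants that may also depend on $K_*$. We write $o(1)$ for quantities that tend to $0$ with $\eps$ when $K_*$ is fixed, uniformly in $t\le t_1\le T$ and in $\vartheta,\gamma$.

Proposition \ref{high} and Lemma \ref{vel} give
\begin{equation}\label{b1}
\|\phi\|_k+\|(V,w)\|_{k-1}\le C_*.
\end{equation}
This defines $E_*$. Let $\tilde\phi=\phi-\bar\phi$ be the remainder, and use a tilde for the other differences as well. We have
\[
\tilde V=\tilde v+(\tilde q+\tilde\Theta)\nabla\phi+\bar b\,\nabla\tilde\phi.
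\]
Hence Proposition \ref{stab} and \eqref{close} give
\[
\|\tilde\phi\|_1+\|(\tilde V,\tilde w)\|_{L^2}\le C_*\eps^{1/4}.
\]
Interpolating with \eqref{b1}, we get $\|\tilde\phi\|_{n+2}+\|(\tilde V,\tilde w)\|_{\cH^{n+1}}=o(1)$. By \eqref{b1}, the $z$-derivatives of $\nabla\tilde\phi$, $\tilde V$ and $\tilde w$ are bounded by $C_*$ in $\cH^{n+1}$. Therefore \eqref{trace} yields
\begin{equation}\label{b2}
\|\tilde\phi\|_{n+1}+\|(\nabla\tilde\phi,\tilde V,\tilde w)\|_{\cL^{n+1}}=o(1).
\end{equation}

We insert \eqref{b2} in the formulas \eqref{alg}. Recall that $0\le\Theta\le1$, and that $\Theta=\bar\Theta$ for $|z|>\eps$. For small $\eps$ we obtain
\begin{equation}\label{b3}
\|v\|_{\cL^{n+1}}\le C_0,\qquad \operatorname*{ess\,sup}_{|z|>\eps}\|v-\bar v\|_{H^{n+1}}=o(1).
\end{equation}
The first bound does not depend on $K_*$. So \eqref{hest} gives $\|h-1\|_{\cL^n}\le C_0$.

It remains to bound $h$ from below. Let $e=h-(1-\chi)\bar h$. Using \eqref{evol2} for both solutions, we find
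\[
\partial_te+\dv(ev)=(1-\chi)\dv\big(\bar h(\bar v-v)\big)-\chi'\bar g.
\]
The right-hand side is $o(1)$ in $L^\infty$. This follows from \eqref{b3} for the first term, and from \eqref{gbar} and the choice of $\chi$ for the second. By \eqref{h0} and $A\ge2$, we have $e(0)\ge A^{-1}\chi-C_0\eps$. We integrate along the characteristics of $v$, on which $z$ is constant and $|\dv v|\le C_0$. This gives $e\ge c_0\chi-o(1)$, with $c_0\le\frac12$. Consequently
\[
h\ge c_0\chi+\tfrac12(1-\chi)-o(1)\ge\tfrac12c_0
\]
for small $\eps$.

Together with \eqref{b2}, these bounds show that $\cK(\phi)\le C_0$ when $\eps\le\eps_0(K_*)$. We take $K_*$ larger than this constant and than the bound on $\cK(\phi_0)$ found above. We then fix $E_*$ and $\eps_0$.
\end{proof}

We may assume that $\|\phi_0\|_k\le E_*$. Let $\tau$ be the time given by Theorem \ref{local} for $K_0=K_*$ and $E_0=E_*$. That theorem, with $m=k+1$, gives a solution on $[0,\tau]$ with $\cK(\phi)\le2K_*$. Proposition \ref{boot} shows that the hypotheses of the theorem hold again at time $\tau$, with the same constants. After finitely many steps we obtain a solution on $[0,T]$ such that
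\begin{equation}\label{final}
\cK(\phi)\le K_*,\qquad \|\phi\|_k\le E_*.
\end{equation}
Set $f_s(t,x)=\varphi(t,x,\eps s)$. Then $\partial_sf_s=\eps h$, and the last two estimates in \eqref{mainest} follow from \eqref{final} and \eqref{trace}.

\subsection{Estimate of the distance to the interface}
From now on constants have the dependence stated in Theorem \ref{main}. Let $F=\phi|_{z=0}$. We first show that $F$ nearly solves the Muskat equation:
\begin{equation}\label{resid}
\|\partial_tF-\cM(F)\|_{L^\infty}\le C\eps.
\end{equation}
The measure $\mu=-\Theta'$ is a probability measure on $[-\eps,\eps]$, and $\Theta(z)=\int\mathbf 1_{\{z<z'\}}\,d\mu(z')$ almost everywhere. Let $w^{z'}$ be given by \eqref{darcy} for the same $\phi$ and the profile $\mathbf 1_{\{z<z'\}}$. By linearity, and since $g$ vanishes at $z=0$,
\[
\partial_tF=w|_{z=0}=\int w^{z'}|_{z=0}\,d\mu(z').
\]
Lemma \ref{vel} gives $|\partial_zw^{z'}|\le C$. The definition of $\cM$ gives $w^{z'}|_{z=z'}=\cM(\phi|_{z=z'})$. Moreover, $\|\phi|_{z=z'}-F\|_{W^{2,\infty}}\le C|z'|$ because $h-1\in\cL^n$.

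To obtain \eqref{resid}, it now suffices to note that $\cM$ is Lipschitz from bounded subsets of $W^{2,\infty}$ to $L^\infty$. Indeed, for $|\alpha|\le1$ the integrand in \eqref{defM} has Lipschitz constant $C|\alpha|^{1-d}$ as a function of $f$. For $|\alpha|\ge1$ we subtract the odd term $\alpha\cdot\nabla f(x)/|\alpha|^{d+1}$, and what remains has Lipschitz constant $C|\alpha|^{-d-1}$.

We compare $F$ and $f$ by the maximum point argument of \cite[Section 5]{CNX}. The function $\psi=F-f$ tends to zero as $|x|\to\infty$. Let $x_t$ be a point where $|\psi(t,\cdot)|$ is maximal, and suppose that $\psi(t,x_t)>0$. The other sign is treated in the same way. At $x_t$ we have $\nabla F=\nabla f=:P$ and $0\le\delta_\alpha\psi\le2\|\psi\|_{L^\infty}$. Put
\[
J(\alpha,\lambda)=\frac{P\cdot\alpha-\lambda}{(|\alpha|^2+\lambda^2)^{\frac{d+1}2}},\qquad
\partial_\lambda J=-\frac{1+(d+1)\frac{\lambda(P\cdot\alpha-\lambda)}{|\alpha|^2+\lambda^2}}{(|\alpha|^2+\lambda^2)^{\frac{d+1}2}}.
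\]
For $\lambda$ between $\delta_\alpha f$ and $\delta_\alpha F$, the $W^{2,\infty}$ bounds give $|P\cdot\alpha-\lambda|\le C\min\{|\alpha|,|\alpha|^2\}$. Hence $|\partial_\lambda J|\le C|\alpha|^{-d-1}$ for all $\alpha$, and $\partial_\lambda J\le0$ for $|\alpha|\le c$. It follows that, at $x_t$,
\[
\cM(F)-\cM(f)=\frac1{|\mathbb S^d|}\int\!\!\int_{\delta_\alpha f}^{\delta_\alpha F}\partial_\lambda J\,d\lambda\,d\alpha\le C\int_{|\alpha|>c}\frac{\delta_\alpha\psi}{|\alpha|^{d+1}}\,d\alpha\le C\|\psi\|_{L^\infty}.
\]
With \eqref{resid}, this gives $\frac d{dt}\|\psi\|_{L^\infty}\le C(\|\psi\|_{L^\infty}+\eps)$ for almost every $t$. Since $\psi(0)=\eps\gamma(\cdot,0)$, we conclude that $\|\psi(t)\|_{L^\infty}\le C\eps$. As $|f_s-F|\le C\eps$, the first estimate in \eqref{mainest} follows.

Finally, assume that $\vartheta$ is smooth and that $\rho_0-\Theta(y)\in H^\infty$. By \eqref{alg} and Lemma \ref{vel}, $u$ and $\rho$ are Lipschitz on $[0,T]$, with constants depending on $\eps$. The function $\varrho=\rho-\Theta(y)$ belongs to $L^\infty_tL^2$ and solves
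\[
\partial_t\varrho+u\cdot\nabla_{x,y}\varrho=-\Theta'(y)\,u\cdot e_y,\qquad u=-\mathbb P(\varrho e_y),
\]
where $\mathbb P$ is the Leray projection. Two Lipschitz solutions of this system with the same datum coincide, by the $L^2$ estimate for their difference. The system also has a local $H^\infty$ solution, which continues as long as $\nabla_{x,y}u$ and $\nabla_{x,y}\varrho$ are bounded. This follows from the standard argument recalled in the proof of Lemma \ref{smooth}. The two solutions agree, so $\varrho\in C([0,T];H^\infty)$. The proof of Theorem \ref{main} is complete. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Let $t_j\downarrow0$ with $t_j<T-T'$. We apply Theorem \ref{main} to $f(t_j+\cdot)$ on $[0,T']$, with $A=2$ and a fixed smooth $\vartheta$. We take $\eps$ so small that the constant $C=C_j$ in \eqref{mainest} satisfies $C_j\eps\le1/j$. We take $\gamma=\eps^{-1}(F_j-f(t_j))$, where $F_j\in H^\infty$ is so close to $f(t_j)$ that $\|\gamma\|_{H^{d+6}}\le1$. The solution $\rho^j$ is then classical. The claim holds with $\eps_j=1/j+\sup_{t\le T'}\|f(t_j+t)-f(t)\|_{L^\infty}$.
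\end{proof}

\section{Uniqueness}\label{sec5}
\begin{proof}[Proof of Proposition \ref{stab}]
We denote differences by a tilde, so that $\tilde\phi=\phi-\bar\phi$, and we put $\varpi=\|\tilde\Theta\|_{L^2(\R)}$. Subtracting the equations \eqref{darcy} gives
\[
B\tilde W+D\tilde\Pi=-\tilde B\,\bar W-\Theta D\tilde\phi-\tilde\Theta D\bar\phi.
\]
We test this with the divergence-free field $\tilde W$. Since $\bar W$ is bounded and $D\bar\phi\in\cL^0$, we get
\begin{equation}\label{Wdiff}
\|\tilde W\|_{L^2}+\|(\tilde v,\tilde q)\|_{L^2}\le C\big(\|\tilde\phi\|_1+\varpi\big).
\end{equation}

For each solution, we apply $\partial_j=\partial_{x_j}$ to \eqref{evol2} and to the second equation in \eqref{darcy}, and then we subtract. The functions $(\eta,v',q',\Pi')=\partial_j(\tilde\phi,\tilde v,\tilde q,\tilde\Pi)$ satisfy \eqref{La}--\eqref{Lc} around $\phi$, with
\begin{align*}
r_1&=\partial_j\tilde g-\tilde v\cdot\nabla\partial_j\bar\phi-\partial_j\bar v\cdot\nabla\tilde\phi,\\
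r_2&=-e_j\,\partial_z\tilde g+\tilde v\,\partial_j\bar h+\tilde h\,\partial_j\bar v,\\
r_3&=-\partial_j\bar q\,D\tilde\phi-(\tilde q+\tilde\Theta)D\partial_j\bar\phi.
\end{align*}
We can take $Y_0=-e_j\partial_z\tilde\phi(0)$. The functions $\nabla\bar v$, $\nabla\bar q$ and $\nabla D\bar\phi$ are bounded, and $\nabla D\bar\phi\in\cL^0$. By \eqref{Wdiff},
\[
\|r\|_{L^2}\le C\big(\|\tilde\phi\|_1+\varpi+\|\tilde g\|_1\big).
\]
Proposition \ref{lin} now controls $\|\partial_j\tilde\phi\|_{L^2}+\|\partial_j\tilde h\|_{\cH^{-1}}$. The undifferentiated equations give
\[
\|\partial_t\tilde\phi\|_{L^2}+\|\partial_t\tilde h\|_{\cH^{-1}}\le C\big(\|\tilde W\|_{L^2}+\|\tilde g\|_1\big).
\]
Summing over $j$ and using \eqref{Wdiff}, we arrive at
\[
\|\tilde\phi(t)\|_1\le C\Big(\|\tilde\phi(0)\|_1+\int_0^t\big(\|\tilde\phi\|_1+\varpi+\|\tilde g\|_1\big)\Big).
\]
Gronwall's lemma and \eqref{Wdiff} give the result.
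\end{proof}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{vel}]
Since $\Theta$ does not depend on $x$, equation \eqref{darcy} implies
\[
B\partial^aW+D\partial^a\Pi=-\Theta D\partial^a\phi-[\partial^a,B]W,\qquad \dv_{x,z}\partial^aW=0.
\]
Testing with $\partial^aW$, we obtain
\begin{equation}\label{ell}
\|\partial^aW\|_{L^2}\le C\big(\|\partial^aD\phi\|_{L^2}+\|[\partial^a,B]W\|_{L^2}\big).
\end{equation}
In the inductions below, this is justified by replacing the last derivative with a difference quotient.

\emph{Step 1: the case $m=n$.} The matrix $B-I$ is a smooth function of $D\phi$ that vanishes at $0$. So $\|B-I\|_{\cL^n}\le C$. Since $n-1>d/2$, the product of $H^{n-j}$ and $H^{j-1}$ lies in $L^2$ for $1\le j\le n$. Hence, for $1\le|a|\le n$,
\[
\|[\partial^a,B]W\|_{L^2}\le C\|W\|_{\cH^{|a|-1}}.
\]
By \eqref{ell} and induction on $|a|$, we get $\|W\|_{\cH^n}\le C\|\phi\|_{n+1}$. Because $H^n$ is an algebra, multiplication by $h$, $1/h$ and $D\phi$ is bounded on $\cH^n$. Thus $v,q,V,w$ obey the same bound in $\cH^n$. By \eqref{dz}, so do $\partial_zV$ and $\partial_zw$ in $\cH^{n-1}$. Then \eqref{trace} gives
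\[
\|(V,w,\nabla\phi)\|_{\cL^{n-1}}\le C\|\phi\|_{n+1}.
\]
For each $z$, formula \eqref{alg} expresses $(v,q)$ as a smooth function of $(V,w,\nabla\phi)$ that vanishes at the origin, with bounds depending only on $M$. This proves \eqref{velest} for $m=n$. The pointwise bounds follow from $H^{n-1}\subset W^{1,\infty}$ and \eqref{dz}.

\emph{Step 2: the case $m>n$.} We now know that $W$ and $\nabla B$ are bounded by $C(M,K)$. For $|a|=m$, the Moser estimates at fixed $z$ give
\[
\|[\partial^a,B]W\|_{L^2}\le C\big(\|W\|_{\cH^{m-1}}+\|D\phi\|_{\cH^m}\big).
\]
By \eqref{ell} and induction on $m$, we get $\|W\|_{\cH^m}\le C\|\phi\|_{m+1}$. The rest of Step 1 can be repeated with $m$ in place of $n$. All the factors are now bounded by $C(M,K)$, so the Moser estimates for products and compositions are linear in $\|\phi\|_{m+1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{smooth}]
We work in the original variables, with the unknown $\sigma=y-Z$. Its datum belongs to $H^\infty(\R^{d+1})$. Equation \eqref{Zeq} becomes
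\begin{equation}\label{sig}
\partial_t\sigma+U\cdot\nabla_{x,y}\sigma=U\cdot e_y,
\end{equation}
where
\[
U=-\mathbb P\big[(\Theta(y-\sigma)-\Theta(y))e_y\big]+g(t,x,y-\sigma)e_y.
\]
The map $\sigma\mapsto U$ is Lipschitz in $L^2$. By the Moser estimates, $\|U\|_{H^\ell}\le C(\ell,\|\sigma\|_{L^\infty})(1+\|\sigma\|_{H^\ell})$ for every integer $\ell\ge0$. The usual iteration for transport equations \cite[Chapter 3]{BCD} therefore gives a unique local solution of \eqref{sig} in $H^\ell$, for $\ell>\frac{d+3}2$. It satisfies
\[
\frac d{dt}\|\sigma\|_{H^\ell}\le C\Big(\|\nabla_{x,y}U\|_{L^\infty}\|\sigma\|_{H^\ell}+\big(1+\|\nabla_{x,y}\sigma\|_{L^\infty}\big)\|U\|_{H^\ell}\Big).
\]
So the solution stays in $H^\infty$ as long as $\|\sigma\|_{W^{1,\infty}}+\|\nabla_{x,y}U\|_{L^\infty}$ is bounded.

While $\inf\partial_yZ>0$, we can invert $Z(t,x,\cdot)$. This gives $\phi\in C^1_tH^\infty$. The first term of $U$ is in $L^2$ and satisfies Darcy's law, so in the new variables it is the unique solution of \eqref{darcy}. Hence $\phi$ solves \eqref{evol}.

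Suppose that $\cK(\phi)$ is bounded. Then $\partial_yZ=1/h$ is bounded above and below, and $\sigma$ is bounded in $W^{1,\infty}$. Since $\Theta$ is Lipschitz, Lemma \ref{vel} and \eqref{alg} show that $(v,q)$ is Lipschitz in $(x,z)$. Thus $\nabla_{x,y}U$ is bounded, and the solution continues.
\end{proof}

\end{document}
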